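\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\cD}{\mathcal D}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Noncommutative spherical varieties]{Spherical varieties: A classification without commutativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The classification of affine spherical varieties is extended to associative algebras whose highest weight vectors commute. The birational classes of such algebras are shown to correspond to quasi-affine spherical homogeneous spaces with an invariant Poisson structure for which the Borel eigenfunctions commute. Each class is realized by sections of a homogeneous bundle of quantized covers of nilpotent orbits.
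\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $G$ be a connected complex reductive group. The coordinate ring of an affine spherical $G$-variety is a $G$-module $\oplus_{\lambda\in\Gamma}V(\lambda)$, where $\Gamma$ is a finitely generated saturated monoid of dominant weights. Its highest weight vectors can be chosen so that $v_\lambda v_\mu=v_{\lambda+\mu}$. The equivariant, associative and commutative laws with this normalization form the moduli scheme $M_\Gamma$ of Alexeev and Brion \cite{AB}.

To a spherically closed spherical system $\mathscr S$, Cupit-Foutou attaches in \cite{CF} a free monoid $\Gamma(\mathscr S)$. Her main theorem states that $\Hilb(\mathscr S)=M_{\Gamma(\mathscr S)}$ is an affine space with one coordinate for each spherical root. From it she deduces Luna's conjecture \cite{Lu}, which classifies wonderful varieties and thereby spherical homogeneous spaces. The conjecture also follows from the works of Losev \cite{Lo1} and of Bravi and Pezzini \cite{BP}. The tangent space and the irreducible components of $M_\Gamma$ have since been determined for every saturated $\Gamma$, and $M_\Gamma$ is known to be an affine space in the factorial case \cite{BVS,ACF1,ACF2}. Pezzini has carried parts of the theory over to Kac--Moody and to non-reductive groups \cite{Pe1,Pe2}.

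All these results concern commutative algebras. Here we remove commutativity. We call \emph{spherical algebra} the module $\oplus_{\lambda\in\Gamma}V(\lambda)$ equipped with any equivariant associative law such that $v_\lambda v_\mu=v_{\lambda+\mu}$.

Familiar examples are the Weyl algebra under $Sp_{2n}$, the quotient of an enveloping algebra by the Joseph ideal \cite{J1,BJ}, and other multiplicity-free Dixmier algebras \cite{McG}. The closest earlier result is Losev's classification \cite{Lo2} of the filtered quantizations of a given conical symplectic singularity. A spherical algebra, however, comes with no symplectic variety, no filtration of that kind and no moment map. In general its center is large and $G$ acts on it by outer automorphisms. Most of our work consists in finding these structures on the fibers over the center. The commutative classification and Losev's theorem are used as inputs.

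In the first section, we localize a spherical algebra at its highest weight vectors. The second section introduces an explicit finite set $\Theta(\Gamma)$ of roots of $G$, the \emph{Poisson roots} (Definition~\ref{poissonroots}). In the third section we study the moduli scheme $N_\Gamma$ of associative laws. Let $\Sigma(\Gamma)$ be the set of weights of the cotangent space of $M_\Gamma$ at its most degenerate point, as computed in \cite{ACF1}.

\begin{theorem}[Theorem~\ref{Hilb}]
The coordinate ring of $N_\Gamma$ is minimally generated by weight vectors $x_\sigma$, $\sigma\in\Sigma(\Gamma)$, and $h_\theta$, $\theta\in\Theta(\Gamma)$. The $h_\theta$ generate the ideal of $M_\Gamma$.

If no spherical root of $\mathscr S$ is a simple root, twice a simple root, or the root $4\alpha_1+2\alpha_2$ of type $\mathsf G_2$, then $N_{\Gamma(\mathscr S)}$ equals the affine space $\Hilb(\mathscr S)$.
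\end{theorem}

The fourth section contains the classification. Every spherical algebra is birational to a unique \emph{maximal} one. The commutative maximal algebras are the rings $k[G/H]$, with $G/H$ spherical and quasi-affine.

\begin{theorem}[Theorem~\ref{classification}]
There is a bijection between the isomorphism classes of
\begin{enumerate}
\item maximal spherical $G$-algebras $A$, and
\item pairs $(G/H,\pi)$, where $G/H$ is spherical and quasi-affine, and $\pi$ is an invariant Poisson structure for which the Borel eigenfunctions commute.
\end{enumerate}
The $G$-modules $A$ and $k[G/H]$ are isomorphic, and $A=k[G/H]$ if $\pi=0$. The symplectic leaves of $\pi$ are the fibers of a map $G/H\to G/K$, and
$$
A=(k[G]\otimes\mathcal Q)^K,
$$
where $\mathcal Q$ is a filtered quantization of a cover of a spherical nilpotent orbit.
\end{theorem}

The structure $\pi$ is determined by one number for each Poisson root (Remark~\ref{numbers}). Luna's invariants of $G/H$ and these numbers thus determine $A$. The non-maximal algebras are cut out of the maximal ones by linear inequalities, as in Luna--Vust theory (Proposition~\ref{models}). Moreover, the commutativity of the highest weight vectors can be achieved by a twist, unless a specific sign occurs (Proposition~\ref{twist}).

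Two points are left open. We do not classify the algebras in which this sign occurs. And the possible $\pi$ are described by group-theoretic data (Definition~\ref{datum}), not by a list of combinatorial axioms.

Appendix~\ref{covers} gathers results on covers of nilpotent orbits. In Appendix~\ref{innerapp} we prove that $[\fg,\fg]$ acts by inner derivations when the center is trivial.

\bigbreak

\paragraph{\textbf{Notation}}
We work over $k=\mathbb C$. Let $B=TU$ be a Borel subgroup of $G$, let $S$ be the set of simple roots, and let $T_\ad$ be the adjoint torus. Lie algebras are written in gothic letters, that of $U$ being $\mathfrak n$. A prime on a group or a Lie algebra denotes the derived one. For a positive root $\mu$, the vectors $e_\mu$ and $f_\mu$ have weights $\mu$ and $-\mu$. For $J\subset S$, let $P_J=L_JU_J\supset B$ be the associated parabolic subgroup; we write $U_{(\alpha)}$ and $L_{(\alpha)}$ when $J=\{\alpha\}$. Standard facts on spherical varieties can be found in \cite{T}.

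Given $\Gamma$, we set $\Xi=\mathbb Z\Gamma$ and denote the dual cone by $\Gamma^\vee$. Let $S^p$ be the set of simple roots orthogonal to $\Gamma$. Put $P=P_{S^p}$, and let $\fu$ be the nilradical of $\mathfrak p$. Finally, $L_0\subset L_{S^p}$ is the common kernel of the characters in $\Xi$.

\section{Spherical algebras}

\begin{definition}
A \emph{multiplicity-free domain} is an associative unital domain $A$ on which $G$ acts by automorphisms, with $A\simeq\oplus_{\lambda\in\Gamma}V(\lambda)$ for a finitely generated saturated monoid $\Gamma$. Its highest weight vectors satisfy $v_\lambda v_\mu=q(\lambda,\mu)v_\mu v_\lambda$ for an alternating bicharacter $q$ of $\Xi$.

If $q=1$, we call $A$ a \emph{spherical algebra} and we arrange that $v_\lambda v_\mu=v_{\lambda+\mu}$. A \emph{spherical Poisson algebra} is a commutative spherical algebra with an invariant Poisson bracket vanishing on $A^U\times A^U$.
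\end{definition}

For Poisson algebras, the words \emph{center}, \emph{commutator} and \emph{inner} refer to the bracket.

The product of a spherical algebra is a sum of components $m_\tau$, $\tau\in\Xi\cap\mathbb NS$, where $m_\tau$ maps $V(\lambda)\otimes V(\mu)$ to $V(\lambda+\mu-\tau)$. The $\tau\neq0$ with $m_\tau\neq0$ are the \emph{tails} of $A$. Let $d$ be a linear form on $\Xi$. The subspaces $\oplus_{d(\lambda)\leq t}V(\lambda)$ form an algebra filtration if and only if $d\geq0$ on the tails. The product of the graded algebra $\gr_dA$ is then $\sum_{d(\tau)=0}m_\tau$.

For $d$ positive on the tails, we get the ring $A_0=k[X_0]$ of the horospherical variety with weight monoid $\Gamma$. Hence every equivariant associative law with $v_\lambda v_\mu=v_{\lambda+\mu}$ defines a finitely generated domain. Note also that $A^{U_J}$ is a spherical $L_J$-algebra with the same monoid.

\subsection{The big cell}
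For a $B$-module $M$, let $M_\nu^{\leq n}$ be the space of vectors of weight $\nu$ killed by all homogeneous elements of $U(\mathfrak n)$ of height $>n$.

\begin{lemma}\label{bigcell}
Let $A$ be a multiplicity-free domain.
\begin{enumerate}
\item The highest weight vectors form an Ore set. On the localization $A^\circ$, conjugation by $v_\lambda$ is locally finite, and it is unipotent if $q=1$.
\item If $q=1$, then $A^\circ$ is isomorphic to $A_0^\circ=k[P/L_0]$ as a $P$-module.
\item If $q=1$, then $v_\lambda$ is central as soon as one of its powers is central, or $kv_\lambda$ is $\fg$-stable. The same holds for spherical Poisson algebras.
\end{enumerate}
\end{lemma}

We call $A^\circ$ the \emph{big cell} of $A$. It carries an action of $\fg$ by derivations, and $(A^\circ)^U$ has a basis of units $v_\lambda$, $\lambda\in\Xi$.

\begin{proof}
(1) Let $\ell$ and $r$ be the left and right multiplications by $v_\lambda$. They commute with each other and with $U$. Let $a\in A^{\leq n}_\nu$. Apply to $a$ the product of the $\ell-q(\lambda,\nu+\mu)r$ over all $\mu\in\mathbb NS$ of height $n$ with $\nu+\mu\in\Gamma$. The result is killed by the elements of height $\geq n$. By induction, $a$ is killed by a product of operators $\ell-cr$, where each $c$ is a value of $q$. The assertion follows.

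(2) Since $k[P/L_0]$ is an injective $P$-module, the identification of the $\fu$-invariants extends to a $P$-map $A^\circ\to A_0^\circ$. This map is necessarily injective. The dimension of $(A^\circ)^{\leq n}_\nu$ is $\sup_\lambda\dim A^{\leq n}_{\nu+\lambda}$, which depends only on $\Gamma$ and is finite. So the map is bijective.

(3) A unipotent automorphism of finite order is trivial. If $kv_\lambda$ is $\fg$-stable, conjugation by $v_\lambda$ commutes with $\fg$ and fixes every $v_\mu$, so it is trivial as well. In the Poisson case, use the derivation $v_\lambda^{-1}\{v_\lambda,\cdot\}$.
\end{proof}

\subsection{Twists}
A spherical algebra is graded by the quotient of $\Xi$ by the lattice of tails. Multiplying its product by a $2$-cocycle of this group gives a multiplicity-free domain, called a \emph{twist}.

\begin{proposition}\label{twist}
Let $A$ be a multiplicity-free domain. Suppose that for no $\alpha\in S\cap\Xi$ the character $q(\cdot,\alpha)$ has order $2$. Then $A$ is a twist of a spherical algebra.
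\end{proposition}

\begin{proof}
The conjugations $c_\lambda$ by the $v_\lambda$ commute with each other and with $B$. Their generalized eigenspaces grade $A^\circ$ by $\mathrm{Hom}(\Xi,k^\times)$. The vector $v_\mu$ has degree $q(\cdot,\mu)$, and the center has degree $1$. We claim that this grading is $\fg$-stable.

Let $\alpha\in S$, with $[e_\alpha,f_\alpha]=\alpha^\vee$, and let $\delta$ be a non-zero component of degree $\chi\neq1$ of the derivation $f_\alpha$. It commutes with $U$. Since $c_\lambda f_\alpha c_\lambda^{-1}-f_\alpha$ is inner, so is $c_\lambda\delta c_\lambda^{-1}-\delta$. Taking $\chi(\lambda)\neq1$, we see that $\delta=\ad\,z$ for a unique $z$ of degree $\chi$. By uniqueness, $z$ is $U$-invariant of weight $-\alpha$. Thus $\alpha\in\Xi$, $\chi=q(\cdot,-\alpha)$, and $f_\alpha-\delta$ preserves the grading. By assumption, $\chi^2\neq1$.

The algebra $(A^\circ)^{U_{(\alpha)}}$ has a basis $y^iv_\lambda$, where $y$ has weight $-\alpha$ and degree $1$, and $e_\alpha y=1$. The elements
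$$
[y,v_\lambda],\qquad (f_\alpha-\delta)y+y^2,\qquad (f_\alpha-\delta)v_\lambda-\langle\alpha^\vee,\lambda\rangle yv_\lambda
$$
are $U$-invariant. Their weights do not match their degrees, so they vanish. Hence $y$ generates an $f_\alpha$-stable ideal, modulo which $f_\alpha^nv_\lambda=(1-\chi(\lambda))^nz^nv_\lambda$. For $\lambda\in\Gamma$ with $\chi(\lambda)\neq1$, this contradicts the nilpotency of $f_\alpha$ on $V(\lambda)$. The claim is proved.

So $A$ is graded by $\Xi/\mathrm{rad}\,q$, with $V(\lambda)$ in degree $\lambda$. It remains to twist by a cocycle of this group whose commutator is $q^{-1}$.
\end{proof}

The hypothesis is needed. The algebra generated by $x,y,u^{\pm1}$ with $xy-yx=u$, $ux=-xu$ and $uy=-yu$ is a multiplicity-free domain for $GL_2$. Its tail $\alpha$ does not lie in the radical of $q$.

\section{Poisson roots}

\begin{definition}\label{poissonroots}
A \emph{Poisson root} of $\Gamma$ is an element $\theta\in\Xi$ such that:
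\begin{enumerate}
\item $\theta$ is the highest root of a connected subset $J\subset S$, or $\theta=2\alpha_1+\alpha_2$ with $J$ of type $\mathsf G_2$;
\item on the coroots of $J$, every element of $\Xi$ agrees with a rational multiple of $\theta$;
\item every extremal ray of $\Gamma^\vee$ which is positive on $\theta$ contains a non-zero restriction of a simple coroot.
\end{enumerate}
The set of Poisson roots is denoted by $\Theta(\Gamma)$.
\end{definition}

\begin{remark}\label{facet}
Since $-\theta$ is not dominant, some extremal ray is positive on $\theta$. By (2) and (3), this ray is spanned by $\theta^\vee$. So $\theta^\vee$ defines a facet of $\Gamma$.
\end{remark}

\subsection{Invariant bivectors}
A biderivation of $A_0$ has \emph{degree} $\gamma$ if it maps each $V(\lambda)\otimes V(\mu)$ to $V(\lambda+\mu-\gamma)$.

\begin{proposition}\label{bivectors}
Let $\gamma\neq0$. The space of invariant skew biderivations of $A_0$ of degree $\gamma$ is a line $k\pi_\gamma$ if $\gamma\in\Theta(\Gamma)$, and is zero otherwise. If $\pi_\gamma$ satisfies the Jacobi identity, then $\gamma$ is the highest root of its support.
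\end{proposition}

\begin{proof}
The open orbit of $X_0$ is $G/H_0$, where $H_0$ is the product of $L_0$ with the unipotent radical of the parabolic opposite to $P$. We have $\fg/\mathfrak h_0=\fa\oplus\fu$, with $\fa=\mathrm{Hom}(\Xi,k)$. On this orbit, an invariant bivector of degree $\gamma\in\Xi$ is an $\mathfrak h_0$-invariant element of weight $\gamma$,
$$
\pi=a\wedge e_\gamma+\omega,\qquad a\in\fa,\quad \omega\in\Lambda^2\fu .
$$
The first term is absent unless $\gamma$ is a root of $\fu$.

Grade $\fu=\oplus_{i\geq1}\fu_i$ by the sum of the coefficients on $S\setminus S^p$. Take $e_\mu$ and $f_\mu$ dual for an invariant form, and let $\bar\mu\in\fa$ be the image of $[e_\mu,f_\mu]$. It is non-zero for each root $\mu$ of $\fu$.

Modulo $\fa$, we see that $\omega$ is an invariant skew form on $\fu^-$. Then $\omega([x,y],z)$ is skew in $x,y$ and symmetric in $y,z$, hence zero. So $\omega\in\Lambda^2\fu_1$. For a root $\mu$ of $\fu_1$, the component of $f_\mu\pi=0$ in $\fa\otimes\fu$ reads
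\begin{equation}\label{invariance}
\bar\mu\otimes\omega(f_\mu,\cdot)=a\otimes[f_\mu,e_\gamma]_{\fu}.
\end{equation}
Thus $a$ determines $\omega$. Let $\pi\neq0$. Then $a\neq0$, and $e_\gamma$ is fixed by $L_{S^p}'$. The equation $f_\gamma\pi=0$ gives $a\in k\bar\gamma$, so our space is at most a line.

If $e_\gamma\in\fu_1$, its invariance forces $\gamma\in S$. Otherwise, the right-hand side of \eqref{invariance} is non-zero for some $\mu$. Then $\gamma-\mu$ is also a root of $\fu_1$, and both $\bar\mu$ and $\bar\gamma-\bar\mu$ lie in $ka$. Let $J$ be the support of $\gamma$. The coroots of $J\setminus S^p$ thus restrict to positive multiples of a single linear form on $\Xi$. This gives condition (2), and shows that $\gamma$ is dominant for $J$. If $\gamma$ is not the highest root, then $\gamma+\beta$ is a root for some $\beta\in J$. Here $\beta\notin S^p$, so $(\gamma,\beta)>0$, which occurs only in type $\mathsf G_2$. This gives condition (1).

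Conversely, assume (1) and (2). Whenever $\mu$ and $\gamma-\mu$ are roots of $\fu$, we have $2\bar\mu=\bar\gamma$. It follows that
$$
\pi_\gamma=\bar\gamma\wedge e_\gamma+\sum_\mu e_\mu\wedge[f_\mu,e_\gamma],
$$
summed over these $\mu$, is invariant.

As $X_0$ is normal, it remains to test regularity along the $G$-stable prime divisors. These correspond to the extremal rays $\mathbb Q_+D$ of $\Gamma^\vee$ containing no simple coroot. Such a divisor meets the open set $U_{S^p}\times\Spec k[\lambda\in\Xi:\langle D,\lambda\rangle\geq0]$. There, our bivector is $v_{-\gamma}$ times the expression $\pi_\gamma$ in invariant vector fields of the two factors. This expression does not vanish along the divisor, because $\bar\gamma$ is not proportional to $D$. So regularity means $\langle D,\gamma\rangle\leq0$, which is condition (3).

Finally, if $\pi_\gamma$ is Poisson, the preimage in $\fg$ of its image is a subalgebra. For $\gamma=2\alpha_1+\alpha_2$ of type $\mathsf G_2$, this preimage contains $e_{\alpha_1}$ and $e_{\alpha_2}$ but not $e_{3\alpha_1+\alpha_2}$.
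\end{proof}

\subsection{Relations with spherical systems}
Let $\mathscr S=(S^p,\Sigma,\mathbf A)$ be spherically closed, and let $\Gamma(\mathscr S)$ be the monoid spanned by the weights $\lambda_D$ of \cite{CF}. These are weights for the product of $G$ with a torus. By construction, $\Sigma\subset\Xi\cap\mathbb ZS\subset\mathbb Q\Sigma$.

\begin{lemma}\label{noroots}
If $\Sigma$ meets neither $S$ nor $2S$, and does not contain $4\alpha_1+2\alpha_2$ of type $\mathsf G_2$, then $\Theta(\Gamma(\mathscr S))$ is empty.
\end{lemma}

\begin{proof}
Two distinct coroots $\alpha^\vee,\beta^\vee$ with $\alpha,\beta\notin S^p$ are proportional on $\Xi$ only if $\alpha\perp\beta$ and $\alpha+\beta\in\Sigma$. In that case they are equal on $\Xi$.

Let $\theta\in\Xi$ satisfy (1) and (2) of Definition~\ref{poissonroots}. By the preceding remark, and since $\Sigma\perp S^p$, the set $J$ is not of type $\mathsf A_n$ with $n\geq2$. So $J\setminus S^p$ is a single root $\beta$, and $J$ is the component of $\beta$ in $S^p\cup\{\beta\}$. Let $\sigma\in\Sigma$ satisfy $(\theta,\sigma)>0$, that is, $\langle\beta^\vee,\sigma\rangle>0$. The type $\mathsf A_1\times\mathsf A_1$ is excluded for $\sigma$, since it would give $\theta=\beta\notin\Xi$. The table of spherical roots and the compatibility condition with $S^p$ \cite[Appendix B]{CF} leave two possibilities. Either $\sigma$ is a sum of two adjacent simple roots, or $\sigma$ is of type $\mathsf C_n$ with $\alpha_1\notin S^p$. In both cases, $\sigma=\alpha+\theta$ with $\alpha\in S$.

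Distinct spherical roots have non-positive products. An element of $\mathbb Q\Sigma$ having non-positive products with all of $\Sigma$ thus lies in $-\mathbb Q_+\Sigma$. Hence a root $\sigma$ as above exists, and $S_0=S\cap\Xi$ is not empty.

Let $\Sigma_0\subset\Sigma$ consist of the sums of two adjacent elements of $S_0$. Then $|\Sigma_0|<|S_0|$. Applying the above to each $\theta\in S_0$, we see that the elements of $S_0\cup(\Sigma\setminus\Sigma_0)$ have pairwise non-positive products. They lie in an open half-space, so they are linearly independent. But there are more than $|\Sigma|$ of them, all in $\mathbb Q\Sigma$.
\end{proof}

\section{Noncommutative invariant Hilbert schemes}

\subsection{Definition}
For a commutative $k$-algebra $C$, let $N_\Gamma(C)$ be the set of equivariant associative $C$-algebra laws on $C\otimes\oplus_{\lambda\in\Gamma}V(\lambda)$ with $v_\lambda v_\mu=v_{\lambda+\mu}$. This functor is an affine scheme, whose ring is generated by the coefficients of the $m_\tau$, $\tau\neq0$. Giving them degree $\tau$ defines an $\mathbb NS$-grading, that is, an action of $T_\ad$ contracting $N_\Gamma$ to $A_0$. Passing to the opposite algebra is a graded involution, with fixed point scheme $M_\Gamma$.

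When $\Gamma$ is free with basis $(\lambda_D)$, each law is generated by $\oplus_DV(\lambda_D)$. So $N_\Gamma$ parametrizes two-sided ideals of the tensor algebra of this module, as $M_\Gamma$ does for the symmetric algebra.

\subsection{Tangent space}
By \cite{ACF1}, the cotangent space of $M_\Gamma$ at $A_0$ is multiplicity-free. Recall that $\Sigma(\Gamma)$ is its finite set of degrees.

\begin{theorem}\label{Hilb}
The ring $k[N_\Gamma]$ is minimally generated by elements $x_\sigma$ of degree $\sigma\in\Sigma(\Gamma)$ and $h_\theta$ of degree $\theta\in\Theta(\Gamma)$. The $h_\theta$ generate the ideal of $M_\Gamma$. Thus $N_\Gamma=M_\Gamma$ if and only if $\Theta(\Gamma)$ is empty. In particular, $N_{\Gamma(\mathscr S)}=\Hilb(\mathscr S)$ under the assumptions of Lemma~\ref{noroots}.
\end{theorem}

\begin{proof}
A tangent vector at $A_0$ is an invariant Hochschild $2$-cocycle without component of degree $0$. A $2$-cocycle of a commutative algebra is uniquely the sum of a symmetric cocycle and a skew biderivation. The symmetric ones form the tangent space of $M_\Gamma$. The others are given by Proposition~\ref{bivectors}.

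By the graded Nakayama lemma, we get generators $x_\sigma$ fixed by the involution and generators $h_\theta$ sent to their opposites. The fixed point scheme is defined by the latter.
\end{proof}

The cone spanned by the tails of $A$ is therefore spanned by the degrees of the generators which do not vanish at $A$. So it is polyhedral. Each of its extremal rays defines a degeneration $\gr_dA$, whose tails are those of $A$ on that ray.

\begin{remark}\label{numbers}
A spherical Poisson algebra with product $m$ and bracket $\pi$ gives a point $m+\varepsilon\pi$ of $N_\Gamma$ over the dual numbers. Hence $\pi$ is determined by $m$ and the values of the $h_\theta$.
\end{remark}

\subsection{Maximal algebras}
Let $A$ be a spherical algebra, and let $A^{\max}$ be the subalgebra of $\fg$-finite elements of $A^\circ$. We call $A$ \emph{maximal} if $A=A^{\max}$. Two algebras are \emph{birational} if their big cells are isomorphic, compatibly with $B$ and $\fg$. For $\alpha\in S$, let $\Gamma_\alpha$ be the set of $\lambda\in\Xi$ such that $f_\alpha$ acts nilpotently on $v_\lambda$.

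\begin{proposition}\label{models}
\begin{enumerate}
\item Each $\Gamma_\alpha$ is the intersection of $\Xi$ with a rational polyhedral cone. So $A^{\max}$ is a spherical algebra, with monoid $\Gamma^{\max}=\cap_\alpha\Gamma_\alpha$.
\item The spherical algebras birational to $A$ correspond to the submonoids of $\Gamma^{\max}$ which span $\Xi$ and are defined by finitely many rational inequalities $D\geq0$, with each $D$ non-positive on the tails of $A^{\max}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If $A^{U_{(\alpha)}}$ is commutative, then $\Gamma_\alpha$ is the weight monoid of the open $L_{(\alpha)}$-orbit in its spectrum. Otherwise $\alpha$ is a Poisson root for $L_{(\alpha)}$, by Theorem~\ref{Hilb}. Then $\alpha^\vee$ defines a facet of $\Gamma$. Inverting the $v_\lambda$ of that facet, we get $\Gamma_\alpha=\{\lambda\in\Xi:\langle\alpha^\vee,\lambda\rangle\geq0\}$.

(2) Such a submonoid clearly defines a subalgebra with the same big cell. Conversely, let $D$ span an extremal ray of $\Gamma^\vee$ and take a negative value on $\Gamma^{\max}$. This ray contains no simple coroot.

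Suppose that $D$ is positive on an extremal ray of tails of $A$. That ray contains no Poisson root, so the corresponding degeneration is commutative. On its spectrum, $D$ comes from a color, since $G$-stable divisors are non-positive on tails. As this color is not given by a coroot, the tails in question are multiples of a simple root $\alpha$. Now $\alpha$ is not a Poisson root for $L_{(\alpha)}$, so $A^{U_{(\alpha)}}$ is commutative. This algebra has a tail, hence $D$ comes from a color of its spectrum. Thus $D\geq0$ on $\Gamma_\alpha$, a contradiction.

So $-D$ defines a filtration of $A$ whose graded ring is a domain. It extends to a $\fg$-stable filtration of $A^\circ$, hence of $A^{\max}$. Therefore $D\leq0$ on the tails of $A^{\max}$.
\end{proof}

\subsection{Growth of tails}

\begin{lemma}\label{bounded}
Let $A$ be a spherical algebra. A linear form $d$ which is bounded below on the tails of $A$ is non-negative on them.
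\end{lemma}

\begin{proof}
Assume first that $A$ is commutative. Let $|a|$ be the maximum of $d(\lambda)$ over the non-zero components of $a$. Then $|ab|\leq|a|+|b|+c$ for a constant $c$. So $w(a)=\lim|a^n|/n$ exists in $[-\infty,\infty)$. It is $G$-invariant, and $w(ab)\leq w(a)+w(b)$. The binomial formula gives $w(a+b)\leq\max(w(a),w(b))$. The sets $\{w\leq t\}$ thus form a $G$-stable algebra filtration. Since $w(v_\lambda)=d(\lambda)$, it is the filtration defined by $d$.

In general, suppose that $d$ is negative on an extremal ray of tails. Degenerate $A$ to this ray. It now has finitely many tails, and it is not commutative by the first part. Hence the ray contains a Poisson root $\theta$, and the lowest component of the commutator is a non-zero multiple of $\pi_\theta$. This component satisfies the Jacobi identity. So $\theta$ is the highest root of its support $J$.

In $A^{U_J}$, invert the $v_\chi$ with $\chi\perp J$. They are central by Lemma~\ref{bigcell}. By Remark~\ref{facet}, we get a spherical $L_J$-algebra with monoid $\{\lambda\in\Xi:\langle\theta^\vee,\lambda\rangle\geq0\}$. Its tails lie in $\mathbb N\theta$. So its simple submodules $W_n$ of highest weight $n\theta$ span a subalgebra $W$, generated by $W_1$.

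The horospherical degeneration of this $L_J$-algebra is finite over the subalgebra generated by $W_1$ and the $v_\chi$. Hence $\pi_\theta$ does not vanish on $W_1\times W_1$. Among the $W_n$, the module $\Lambda^2W_1$ contains only $W_1$, and only once. So $W_1$ is a Lie algebra isomorphic to $\fl_J'$, and $W$ is a quotient of $U(\fl'_J)$ with a central character. It has therefore finite length as a bimodule.

If $W_1W_n$ does not contain $W_{n-1}$, then $\oplus_{i\geq n}W_i$ is a two-sided ideal. This happens for finitely many $n$ only. For any $j$ and large $n$, we deduce that $W_{n-j}\subset W_1^jW_n$. Thus $W_{n-j}\subset W_iW_n$ for some $i$, and $(i+j)\theta$ is a tail. This contradicts the finiteness of the set of tails.
\end{proof}

\section{Geometrical construction of spherical algebras}

In this section, spherical algebras and spherical Poisson algebras are treated together. Nilpotent covers and their filtered deformations are recalled in Appendix~\ref{covers}.

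\subsection{Central algebras}
We call a spherical (Poisson) algebra \emph{central} if the center of its big cell is $k$.

\begin{proposition}\label{moment}
Let $\cD$ be a maximal central spherical (Poisson) algebra. The connected center of $G$ acts trivially on $\cD$. The action of $\fg'$ is given by a Lie algebra map $\mu:\fg'\to\cD$. This map makes $\cD$ a finite module over $U(\fg')$, respectively $S(\fg')$.
\end{proposition}

\begin{proof}
In the associative case, $\fg'$ acts on $\cD^\circ$ by inner derivations, by Proposition~\ref{inner}. Whitehead's lemma lifts $\fg'\to\cD^\circ/k$ to a map $\mu$. Its image is $\fg$-finite, so it lies in $\cD$. The center of $U(\fg')$ is sent to $\cD^G=k$.

Consider $U(\fg')$-bimodules with this central character whose adjoint action is locally finite with finite multiplicities. They have finite length, and there are finitely many simple ones \cite{BG}. Let $\chi$ be a weight of the connected center of $G$ in $\cD$. The weight space of each $n\chi$, $n\geq0$, is a non-zero bimodule of this kind. It thus contains a simple $\fg'$-module taken from a fixed finite list. Letting $n$ grow, we see that $\chi$, viewed as a rational character of $G$, lies in the closed cone spanned by $\Gamma$. So a positive multiple of $\chi$ lies in $\Gamma$. By Lemma~\ref{bigcell}(3), $\chi=0$. Hence $\cD$ itself has finite length, and it is finitely generated.

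In the Poisson case, $\cD=k[G/H]$. The symplectic foliation is given by a subalgebra $\mathfrak f\supset\mathfrak h$. Regular functions on the open $B$-orbit of $G/N_G(\mathfrak f)$ are central, so $\mathfrak f$ is an ideal. As $G/H$ is spherical, $\mathfrak f\supset\fg'$. The characters of $G/G'H$ are central by Lemma~\ref{bigcell}(3), so $G'$ is transitive. Thus $G/H$ is symplectic, and its moment map is a finite covering of a coadjoint orbit of $G'$. The connected center preserves the fibers, so it acts trivially. Finiteness holds because the boundary of the orbit has codimension at least $2$.
\end{proof}

\begin{proposition}\label{central}
Let $G$ be semisimple. The maximal central spherical algebras are exactly the filtered quantizations of the rings $k[\tilde{\mathcal O}]$, where $\tilde{\mathcal O}$ is a spherical nilpotent cover of $G$, equipped with a $G$-action lifting that on $\tilde{\mathcal O}$. The filtration is determined by the $G$-algebra. The same holds for Poisson algebras and filtered Poisson deformations.
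\end{proposition}

\begin{proof}
Let $\cD$ be maximal and central. Give $\fg$ degree $2$, and choose a good $G$-stable filtration $F$ of the finite module $\cD$. There is a constant $c$ with $F_iF_j\subset F_{i+j+c}$.

The support of $\gr_F\cD$ in $\fg^*$ is the closure of one nilpotent orbit $\mathcal O$. In the associative case, this is Joseph's theorem \cite{J2} for the primitive ideal $\ker\mu$. In the Poisson case, the support is the asymptotic cone of a coadjoint orbit, and we apply \cite{BoK}.

The ring $k[\overline{\mathcal O}]$ is a subquotient of $\cD$ as a $G$-module. So it is multiplicity-free, with monoid $\Gamma_1\subset\Gamma$, and its grading is given by a linear form $d$ on $\Gamma_1$. The module $(\gr_F\cD)^U$ has a finite filtration whose quotients are finite $k[\overline{\mathcal O}]^U$-modules. Hence $\Gamma$ lies in finitely many translates of $\Gamma_1$. So $d$ extends uniquely to a rational form on $\Xi$, and the $F$-degree of $V(\lambda)$ differs from $d(\lambda)$ by a bounded amount. It follows that $d$ is bounded below on the tails. By Lemma~\ref{bounded}, it defines an algebra filtration. This filtration does not depend on $F$, as two good filtrations differ by a bounded shift.

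Put $R=\gr_d\cD$. The non-zero elements of $\mu(\fg)$ have degree $2$, while commutators with them preserve the filtration. Their symbols thus generate a subalgebra $R^\flat$ which is central for the product of $R$. It contains $v_\lambda$ for $\lambda\in\Gamma_1$, hence a power of every $v_\lambda$. By Lemma~\ref{bigcell}(3), $R$ is commutative. It is finite over $R^\flat$, and normal because $\Gamma$ is saturated.

Let $s$ be the least drop of degree in a commutator of $\cD$. The commutator induces a non-zero Poisson bracket of degree $-s$ on $R$, unless $\cD=k$. If $s<2$, then $R^\flat$ is central for this bracket, which is impossible as $R$ is finite over $R^\flat$. Hence $s=2$, and $\Spec R\to\overline{\mathcal O}$ is a finite moment map. By normality, $R=k[\tilde{\mathcal O}]$ for a cover $\tilde{\mathcal O}$, with its usual grading and bracket.

Conversely, let $\cD$ be a filtered deformation as in the statement. It is a multiplicity-free domain, and $q=1$ since $R$ is commutative. The symbol of a central element of $\cD^\circ$ is constant, as $\tilde{\mathcal O}$ is symplectic. So $\cD$ is central. The action of $\fg$ is inner, by lifting $\fg\to R_2$. The algebras $\cD$ and $\cD^{\max}$ have the same lattice and the same ideal $\ker\mu$. So both have monoid $\Xi\cap\mathbb Q_+\Gamma_1$, and they are equal. The given filtration is good and is defined by a linear form, hence it is the one constructed above.
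\end{proof}

\subsection{The algebras attached to a symplectic datum}
Let $K\subset G$ be a closed subgroup with $BK$ open, and let $P_I$ be the stabilizer of $BK$. By the local structure theorem \cite{BLV}, we may conjugate $K$ under $U$ so that
$$
P_I\cap K=L_I'\,T_K,\qquad T_K=T\cap K.
$$
We then call $K$ \emph{standard}. Since $BK$ is irreducible, $K=K^\circ T_K$.

For the ring $R$ of a nilpotent cover, Appendix~\ref{covers} provides a parameter space $\mathfrak P(R)$. Each $\xi\in\mathfrak P(R)$ gives a quantization $\mathcal Q_\xi$, a Poisson deformation $\mathcal P_\xi$, and a group $\mathbb G(R,\xi)$ acting on both.

\begin{definition}\label{datum}
A \emph{symplectic datum} $(K,R,\xi,\varphi)$ consists of
\begin{enumerate}
\item a standard subgroup $K$;
\item the ring $R$ of a spherical nilpotent cover of $L'_I$;
\item a point $\xi\in\mathfrak P(R)$;
\item a homomorphism $\varphi:K\to\mathbb G(R,\xi)$ inducing the given action of $L_I'$ on $R$.
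\end{enumerate}
Data are considered up to conjugation in $G$, graded Poisson isomorphisms of pairs $(R,\xi)$, and conjugation in $\mathbb G(R,\xi)$.
\end{definition}

The spherical nilpotent orbits are those of height at most $3$ \cite{Pa}. Given a datum, let $K/H$ be the open orbit in $\Spec\mathcal P_\xi$. It is symplectic, $k[K/H]=\mathcal P_\xi$, and $H$ is spherical in $G$. The datum is \emph{admissible} if $G/H$ is quasi-affine.

\begin{lemma}\label{induction}
Let $\cD$ be $\mathcal Q_\xi$ or $\mathcal P_\xi$. Then $A=\Ind_K^G\cD$ is a spherical (Poisson) algebra, isomorphic to $k[G/H]$ as a $G$-module. Restriction to $B$ gives an injection
\begin{equation}\label{restriction}
A^\circ\longrightarrow\Ind_{B\cap K}^B\cD^\circ,
\end{equation}
which is bijective if and only if the datum is admissible.
\end{lemma}

\begin{proof}
By Lemma~\ref{automorphisms}, $\mathcal Q_\xi\simeq\mathcal P_\xi$ as $K$-modules. So $A\simeq k[G/H]$ as a $G$-module. Restriction to $B$ is injective because $BK$ is open. The target of \eqref{restriction} is $k[U_I]\otimes Z^\circ$, where $Z=\Ind_{T_K}^T\cD$ is a spherical (Poisson) $L_I$-algebra. Its $B$-eigenvectors are commuting units. Hence $A$ is a spherical (Poisson) algebra and \eqref{restriction} is defined.

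By Lemma~\ref{bigcell}(2), both $B$-modules in \eqref{restriction} are independent of the choice between $\mathcal Q_\xi$ and $\mathcal P_\xi$. Their pieces $M_\nu^{\leq n}$ are finite dimensional, so bijectivity is independent of this choice too. For $\mathcal P_\xi$, the target is the ring of the open $B$-orbit of $G/H$. Bijectivity then means that $G/H$ is quasi-affine.
\end{proof}

\subsection{The classification}

\begin{theorem}\label{classification}
The assignments
$$
(K,R,\xi,\varphi)\longmapsto\Ind_K^G\mathcal Q_\xi\quad\text{and}\quad (K,R,\xi,\varphi)\longmapsto\Ind_K^G\mathcal P_\xi
$$
are bijections from the classes of admissible symplectic data onto the isomorphism classes of maximal spherical algebras and of maximal spherical Poisson algebras, respectively.
\end{theorem}

The maximal spherical Poisson algebras are the rings of the pairs $(G/H,\pi)$ of the introduction, so this gives the bijection announced there. The idea of describing the center by a homogeneous space is borrowed from Moeglin and Rentschler \cite{MR}.

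\begin{proof}
Let $A$ be a maximal spherical (Poisson) algebra. We construct its datum.

\smallskip\noindent\emph{The subgroup.}
Let $C$ be the center of $A^\circ$. It is stable under $B$ and $\fg$, and its $B$-eigenvectors are units. Hence it has no non-zero proper $B$-stable ideal. Being of countable dimension, it has a maximal ideal $\mathfrak m$ with residue field $k$. This embeds $C$ into $k[B]$, with image $k[B/B_1]$ for a closed subgroup $B_1$. Consequently,
$$
A^\circ=\Ind_{B_1}^BE,\qquad E=A^\circ/\mathfrak mA^\circ .
$$
Let $K$ be the stabilizer in $G$ of the ideal $A\cap\mathfrak mA^\circ$. This ideal generates $\mathfrak mA^\circ$, which meets $C$ in $\mathfrak m$. So $B\cap K=B_1$, and $\fk$ is the stabilizer of $\mathfrak m$ in $\fg$. As $\mathfrak b$ spans the tangent space of $B/B_1$, we have $\mathfrak b+\fk=\fg$. Moving $\mathfrak m$ under $U$, we make $K$ standard.

\smallskip\noindent\emph{The fiber.}
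The center of $E$ is $k$. Let $\Xi_K$ be the lattice of weights of $C^U$. Then $E^{U\cap L_I}=k[\Xi/\Xi_K]$, and $\Xi/\Xi_K$ is torsion-free by Lemma~\ref{bigcell}(3).

Let $\cD$ be the $\fl_I'$-finite part of $E$. It contains the image $\bar A$ of $A$. It is multiplicity-free under $L'_IT_K^\circ$, with monoid $(\cap_{\alpha\in I}\Gamma_\alpha)/\Xi_K$. By Proposition~\ref{models}, it is a spherical (Poisson) algebra for this group. Its big cell is $E$, so it is maximal and central. By Proposition~\ref{moment}, the same is true for the group $L'_I$. Proposition~\ref{central} now identifies $\cD$, with its canonical filtration, with some $\mathcal Q_\xi$ or $\mathcal P_\xi$.

\smallskip\noindent\emph{The action.}
Both $\fk$ and $T_K$ act on $E$ and preserve $\cD$. The group $T_K$ preserves the filtration. The symbols of the derivations given by $\fk$ span a finite dimensional Lie algebra of Poisson derivations of $R$, containing the image of $\fl_I'$. By (a) and (b) of Appendix~\ref{covers}, their Hamiltonians have degree at most $2$. So $\fk$ preserves the filtration too.

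The filtered automorphisms of $\cD$ which stabilize $\bar A$ form an algebraic group. It acts faithfully on $\bar A$, since $\cD$ lies in a localization of $\bar A$. Its image contains those of $K^\circ$ and $T_K$. Hence the action of $K$ on $\bar A$ extends to a filtered action on $\cD$. By Lemma~\ref{automorphisms}, this action is a homomorphism $\varphi:K\to\mathbb G(R,\xi)$.

\smallskip\noindent\emph{Conclusion.}
The $K$-map $A\to\cD$ yields inclusions $A\subset\Ind_K^G\cD\subset A^\circ$. They are compatible with $\fg$, since a derivation of $A$ extends uniquely to $A^\circ$. By maximality, $A=\Ind_K^G\cD$. By Lemma~\ref{induction}, the datum is admissible. The only choice made is that of $\mathfrak m$, and all choices are conjugate under $B$. So the class of the datum depends only on $A$.

Conversely, start with an admissible datum and let $A=\Ind_K^G\cD$. By \eqref{restriction}, the center of $A^\circ$ is $k[B/B\cap K]$. Apply the construction to $A^{\max}$ and the base point. We obtain a subgroup $K_1$ with $B\cap K_1=B\cap K$. Its Lie algebra contains $\fk$, so $K_1$ has the same Lie algebra as $K$, and $K_1=K^\circ T_K=K$. The fiber is $\cD^\circ$, so we recover the $K$-algebra $\cD$. By Proposition~\ref{central} we recover its filtration, and hence the datum. Finally, $A^{\max}=\Ind_K^G\cD=A$.
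\end{proof}

\begin{example}
Let $G=SL_{2n}$ and $K=Sp_{2n}$, so that $L_I'=(SL_2)^n$. Let $R$ be the polynomial ring of $k^{2n}$, with the linear action of $K$. Then $H$ is the stabilizer of a non-zero vector in $Sp_{2n}$, and $G/H$ is a model homogeneous space. The corresponding algebra consists of the sections of the bundle of Weyl algebras over $SL_{2n}/Sp_{2n}$. It is a noncommutative domain containing every simple $G$-module exactly once. For $n\geq2$, the action of $\fg$ on it is not inner.
\end{example}

\appendix

\section{Basic material on nilpotent covers}\label{covers}

A \emph{nilpotent cover} of a connected semisimple group $L$ is a homogeneous space $\tilde{\mathcal O}$ with a finite equivariant map onto a nilpotent orbit in $\fl^*$, possibly zero. The ring $R=k[\tilde{\mathcal O}]=\oplus_{i\geq0}R_i$ is graded so that $\fl$ maps to $R_2$. We have $R_0=k$, and the Poisson bracket has degree $-2$. Let $\Aut(R)$ be the group of graded Poisson automorphisms.

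A \emph{filtered quantization} of $R$ is a filtered associative algebra $\cD$ with $[\cD_{\leq i},\cD_{\leq j}]\subset\cD_{\leq i+j-2}$, together with a Poisson isomorphism $\gr\,\cD\simeq R$. \emph{Filtered Poisson deformations} are defined likewise. We use the following facts.

\smallskip\noindent(a) Every Poisson derivation of $R$ is Hamiltonian. Indeed, it gives a closed $1$-form on $\tilde{\mathcal O}$, whose fundamental group is finite.

\smallskip\noindent(b) (Brylinski--Kostant \cite{BK}) The Lie algebra $R_2$ is semisimple, and the bracket $R_1\times R_1\to k$ is non-degenerate. Every finite dimensional Lie subalgebra of $R$ containing the image of $\fl$ lies in $R_0\oplus R_1\oplus R_2$.

\smallskip\noindent(c) (Namikawa \cite{N}, Losev \cite{Lo2}; see \cite[Chapter 4]{LMM} for the equivariance) There is a space $\mathfrak P(R)$, the quotient of the Namikawa space by its Weyl group, on which $\Aut(R)$ acts. There are equivariant bijections $\xi\mapsto\mathcal Q_\xi$ and $\xi\mapsto\mathcal P_\xi$ from $\mathfrak P(R)$ onto the isomorphism classes of filtered quantizations and of filtered Poisson deformations.

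\smallskip
Regard $R_1$ as a vector group and set $\mathbb G(R,\xi)=R_1\rtimes\Aut(R)_\xi$.

\begin{lemma}\label{automorphisms}
The groups of filtered automorphisms of $\mathcal Q_\xi$ and of $\mathcal P_\xi$ are isomorphic to $\mathbb G(R,\xi)$, canonically up to conjugation by $R_1$. The $\mathbb G(R,\xi)$-modules $\mathcal Q_\xi$ and $\mathcal P_\xi$ are isomorphic.
\end{lemma}

\begin{proof}
Let $\cD$ be either algebra. By (c), its filtered automorphisms induce exactly $\Aut(R)_\xi$ on $R$. An automorphism inducing the identity is the exponential of a derivation lowering the degree. By (a), such a derivation is the commutator with an element of $\cD_{\leq1}$. So the kernel is $R_1$. By (b), it acts simply transitively on the complements of $k$ in $\cD_{\leq1}$. The stabilizer of one complement is therefore a section.

The subspace $\cD_{\leq1}$ generates a Weyl algebra $W$, respectively its Poisson analogue. Commutators with $\cD_{\leq1}$ are locally nilpotent, so $\cD=W\otimes\cD_1$, where $\cD_1$ is the centralizer of $W$. Symmetrization identifies the two versions of $W$ as modules. The group $R_1$ acts trivially on $\cD_1$. The group $\Aut(R)_\xi$ has Lie algebra $R_2$, so it is reductive. Hence in both cases the module $\cD_1$ is isomorphic to $\gr\,\cD_1$, the Poisson centralizer of $R_1$ in $R$.
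\end{proof}

\section{Inner derivations}\label{innerapp}

\begin{proposition}\label{inner}
If $A$ is a central spherical algebra, then $\fg'$ acts on $A^\circ$ by inner derivations.
\end{proposition}

The guiding idea is Drinfeld's \cite{D}: an invariant star product on a group is governed by a subalgebra carrying a symplectic form.

\subsection{Formality on the big cell}
Put $Y=P/L_0$, $O=k[Y]=A_0^\circ$ and $\mathbb K=k((\hbar))$. Consider the product $\sum\hbar^{2\mathrm{ht}(\tau)}m_\tau$ on $k[\hbar]\otimes A$. Localize at the $v_\lambda$ and complete. We obtain a flat $P$-equivariant deformation $\hat A$ of $O$. As $O$ is an injective $P$-module, $\hat A\simeq O[[\hbar]]$ as a $P$-module. Rescaling each $V(\lambda)$ by a power of $\hbar$ embeds $\mathbb K\otimes A^\circ$ in $\hat A[\hbar^{-1}]$. By Lemma~\ref{bigcell}(2) and a count of dimensions,
\begin{equation}\label{finitepart}
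\hat A[\hbar^{-1}]^{\leq n}_\nu=\mathbb K\otimes(A^\circ)^{\leq n}_\nu .
\end{equation}

Let $\kappa$ lie in the interior of $\Gamma$. Take the functions $(xv_\kappa)/v_\kappa$ for $x$ in a basis of $\fu^-$, and the $\log v_\lambda$ for $\lambda$ in a basis of $\Xi$. They are flat coordinates on $Y$, in which $P$ acts by affine transformations.

Kontsevich's formality morphism for affine space \cite{K} is given by polydifferential operators with constant coefficients. It is equivariant under affine transformations. Its components of order $\geq2$ vanish when one argument is a linear vector field, hence, by translation invariance, an affine one. It thus defines a $P$-equivariant $L_\infty$-quasi-isomorphism from the polyvector fields on $Y$ to the Hochschild cochains of $O$. It remains a quasi-isomorphism on $P$-invariants. Indeed, the invariant cochains are $\mathrm{Hom}_{L_0}(O^{\otimes n},k)$, with cohomology $(\Lambda^\bullet T_oY)^{L_0}$, where $o$ is the base point.

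Hence $\hat A$ is $P$-equivariantly isomorphic to the quantization of a $P$-invariant formal Poisson structure $\pi$. Twisting by $\pi$, the formality morphism induces two $P$-equivariant $k[[\hbar]]$-linear isomorphisms:
\begin{enumerate}
\item from the Casimir functions of $\pi$ onto the center of $\hat A$;
\item from Poisson vector fields modulo Hamiltonian ones onto derivations of $\hat A$ modulo inner ones.
\end{enumerate}
The second is a map of Lie algebras. It sends the class of $x\in\mathfrak p$ to the class of $x$.

\subsection{Proof of Proposition~\ref{inner}}
The algebra $\fg$ acts on $\hat A$. For $x\in\fg$, choose a Poisson vector field $F_x$ representing the class of $x$, linearly in $x$ and with $F_x=x$ on $\mathfrak p$. Extend scalars to $\mathbb K$. Since $\pi$ is $P$-invariant, its image $\mathcal F$ is a subbundle of the tangent bundle. It is involutive and preserved by the $F_x$. Therefore
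$$
\mathfrak f=\{x\in\mathbb K\otimes\fg:\ F_x(o)\in\mathcal F_o\}
$$
is a subalgebra normalized by $L_0$. As $B$ is transitive on $Y$, we have $\mathfrak f+\mathfrak b=\fg$ and $\mathcal F_o=(\mathfrak f\cap\mathfrak b)o$ over $\mathbb K$.

Let $N$ be the normalizer of $\mathfrak f$ in $G_{\mathbb K}$. Regular functions on the open orbit $B/(B\cap N)$ of $G/N$ pull back to Casimir functions on $Y$. If $N\neq G$, there is a non-constant one in some $\mathbb K\otimes O_\nu^{\leq n}$. By (1) and \eqref{finitepart}, the center of $A^\circ$ is then larger than $k$. So $\mathfrak f$ is an ideal. The quotient by $\mathfrak f$ is solvable, so $\mathfrak f\supset\fg'$.

Modulo $\mathcal F$, the field $F_x$ depends $B$-equivariantly on $x$. For $x\in\fg'$, it is thus tangent to $\mathcal F$ everywhere. Let $\omega$ be the symplectic form on $\mathcal F$. For $x,y\in\fg'$, the bracket $[F_x,F_y]$ is, up to sign, the Hamiltonian field of $\omega(F_x,F_y)$. As $\fg'$ is perfect, (2) shows that it acts on $\hat A[\hbar^{-1}]$ by inner derivations.

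Let $e$ be a root vector, and let $z\in\hat A[\hbar^{-1}]$ satisfy $\ad\,z=e$. We may replace $z$ by its component of the same $T$-weight as $e$. The elements of $U(\mathfrak n)$ of large height send $z$ to the center. The center is killed by $\mathfrak n$, which acts by inner derivations. So $z$ lies in $\mathbb K\otimes A^\circ$ by \eqref{finitepart}. Applying a $k$-linear form $\mathbb K\to k$ which sends $1$ to $1$, we may take $z\in A^\circ$. Root vectors generate $\fg'$, and the proposition follows. \qed

\end{document}
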